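\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bT}{\mathbf T}
\newcommand{\bi}{\mathbf i}
\newcommand{\size}{\operatorname{size}}
\newcommand{\energy}{\operatorname{energy}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Non-smooth bilinear square functions]{Boundedness of non-smooth bilinear square functions and applications to bilinear Marcinkiewicz multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

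\begin{abstract}
We prove the bilinear Littlewood--Paley inequality for dyadic strips with sharp cutoffs, and its analogues of higher lacunary order, in the whole Lacey--Thiele range of exponents. We deduce the Marcinkiewicz multiplier theorem for symbols $m(\xi-\eta)$. In the local $L^2$ range, bounded $\rho$-variation on dyadic intervals is sufficient for boundedness exactly when $\rho<2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We first recall the linear theorems whose bilinear counterparts are the subject of this paper. Write $\pi_\omega$ for the Fourier multiplier with symbol $\one_\omega$, and call the intervals $\pm[2^n,2^{n+1}]$, $n\in\Z$, the \emph{dyadic blocks}. For $d\ge1$ consider the closed countable set
$$Z_d:=\{0\}\cup\{\pm2^{n_1}\pm\dots\pm2^{n_k}:\ 1\le k\le d,\ n_1>\dots>n_k\},$$
and let $\Omega_d$ be the family of components of $\R\setminus Z_d$. Thus $\Omega_1$ is the usual dyadic decomposition.

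\begin{theorem}[\cite{LP}; see \cite{SS} for $d\ge2$]\label{thm:lp}
For $1<p<\infty$,
$$\Big\|\Big(\sum_{\omega\in\Omega_d}|\pi_\omega f|^2\Big)^{1/2}\Big\|_p\le C\|f\|_p .$$
\end{theorem}

For $p\ge2$, Rubio de Francia \cite{RF} extended this inequality to all families of disjoint intervals. The best known use of these estimates is the following multiplier theorem. For $\rho\ge1$ put
$$\|m\|_{(\rho)}:=\|m\|_\infty+\sup\Big(\sum_k|m(u_{k+1})-m(u_k)|^\rho\Big)^{1/\rho},$$
where the supremum is over finite increasing sequences lying in a single dyadic block.

\begin{theorem}[\cite{M} for $\rho=1$, \cite{CRS}]\label{thm:crs}
If $\|m\|_{(\rho)}<\infty$ for some $\rho\in[1,2]$, then $m$ is a Fourier multiplier of $L^p(\R)$ for all $1<p<\infty$.
\end{theorem}

\medskip
We turn to the bilinear theory. A bounded function $m$ on $\R$ defines the operator
$$T_m(f,g)(x):=\frac1{4\pi^2}\iint m(\xi-\eta)\widehat f(\xi)\widehat g(\eta)e^{ix(\xi+\eta)}\,d\xi\,d\eta ,$$
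and $m=\operatorname{sgn}$ gives the bilinear Hilbert transform. We call $(p,q,r)$ \emph{admissible} if
$$1<p,q\le\infty,\qquad 0<\frac1r=\frac1p+\frac1q<\frac32 .$$
For such exponents the number
$$\sigma:=\Big(\frac1p-\frac12\Big)_++\Big(\frac1q-\frac12\Big)_++\Big(\frac12-\frac1r\Big)_+$$
lies in $[0,\frac12)$. It vanishes exactly in the local $L^2$ range $p,q\ge2\ge r$.

\begin{theorem}[\cite{LT1,LT2}]
The bilinear Hilbert transform maps $L^p\times L^q$ into $L^r$ for all admissible exponents.
\end{theorem}

The same holds for symbols satisfying the Mikhlin condition \cite{GN,MTT}. A family $\Omega$ of disjoint intervals gives rise to the \emph{non-smooth bilinear square function}
$$S_\Omega(f,g):=\Big(\sum_{\omega\in\Omega}|T_{\one_\omega}(f,g)|^2\Big)^{1/2},$$
and to a smooth version, in which $\one_\omega$ is replaced by a bump adapted to $\omega$. The smooth version was bounded by Lacey \cite{L1} and by Mohanty and Shrivastava \cite{MS} for translates of one interval, by Bernicot and Shrivastava \cite{BS} for well-distributed intervals of comparable lengths, and by Diestel \cite{D} and Bernicot \cite{B1} for the dyadic family.

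In the linear theory one passes from smooth to sharp cutoffs by composing with a vector-valued Hilbert transform. As is stressed in \cite{BS}, this step has no bilinear substitute. Each endpoint of each interval carries its own bilinear Hilbert transform, and all of them act on the same two functions. According to \cite{BS} and to the recent account in \cite{B2}, sharp cutoffs have been treated in just one case.

\begin{theorem}[\cite{B1}]
If $\Omega$ consists of equally spaced intervals of equal length, then $S_\Omega$ maps $L^p\times L^q$ into $L^r$ for admissible exponents with $2<p,q<\infty$ and $r<2$.
\end{theorem}

For general families there is the following estimate for smooth cutoffs.

\begin{theorem}[\cite{B2}]\label{thm:b2}
For admissible exponents and $\epsilon>0$, the smooth square function of a finite family $\Omega$ of disjoint intervals has norm at most $C_\epsilon(\#\Omega)^{\sigma+\epsilon}$.
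\end{theorem}

In particular, the bilinear form of the original inequality of Littlewood and Paley has remained open, for every choice of exponents. Our first result establishes it.

\begin{theorem}\label{thm:A}
Let $d\ge1$ and let $(p,q,r)$ be admissible. For all $f,g\in\mathcal S(\R)$,
$$\|S_{\Omega_d}(f,g)\|_r\le C\|f\|_p\|g\|_q .$$
Moreover $\|T_m(f,g)\|_r\le C\|m\|_\infty\|f\|_p\|g\|_q$ whenever $m$ is constant on each interval of $\Omega_d$.
\end{theorem}

The second result improves Theorem \ref{thm:b2} in two ways: the cutoffs are sharp, and only the number of intervals in a single dyadic block matters.

\begin{theorem}\label{thm:B}
Let $\Omega$ be a family of disjoint intervals such that each dyadic block contains at most $K\ge1$ of them. For admissible exponents and $\epsilon>0$,
$$\|S_\Omega(f,g)\|_r\le C_\epsilon K^{\sigma+\epsilon}\|f\|_p\|g\|_q .$$
\end{theorem}

As in the linear case, a main motivation is the multiplier problem. We obtain the following bilinear form of Theorem \ref{thm:crs}.

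\begin{theorem}\label{thm:C}
Let $(p,q,r)$ be admissible and $1\le\rho<2$. If $\sigma<\frac1\rho-\frac12$, then
$$\|T_m(f,g)\|_r\le C\|m\|_{(\rho)}\|f\|_p\|g\|_q .$$
In particular, every Marcinkiewicz multiplier ($\rho=1$) gives an operator which is bounded for all admissible exponents. On the other hand, there is a function $m$ with $\|m\|_{(2)}<\infty$ such that $T_m$ is unbounded for all admissible exponents.
\end{theorem}

We also bound the bilinear Hilbert transform with maximal lacunary modulations (Corollary \ref{cor:max}).

\medskip
Our proof follows the size and energy method of \cite{LT1,LT2,MTT}. The idea of grouping the tri-tiles of different strips which share the tile of one function comes from \cite{B1} and is also used in \cite{BS}. We pass from a local estimate to the full range as in \cite{BM}.

The new point is the energy estimate, Proposition \ref{prop:energy}. A wave packet now belongs to tri-tiles of infinitely many strips, so the selected trees are not orthogonal, and we replace orthogonality by two facts. First, among $N$ trees, the number of top frequencies near a given point doubles at only $O(\log N)$ scales. This controls the coefficients which are not smaller than a power of $1/N$. Second, two trees can interact through different dyadic blocks only at the scale of the distance between their top frequencies. This controls the remaining coefficients.

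Part 1 contains the proofs of Theorems \ref{thm:A} and \ref{thm:B}, and Part 2 the applications.

\section{Notation}

We use $\widehat f(\xi)=\int f(x)e^{-ix\xi}dx$ and $\langle f,g\rangle=\int f\overline g$. The Hardy--Littlewood maximal operator is $M$, and $M_uf=(M|f|^u)^{1/u}$. Implicit constants may depend on $d$, $\epsilon$ and the exponents, but never on $K$. We fix an integer $V\ge4(d+3)$ and a power of two $A\ge10^4V$.

A \emph{bump} adapted to an interval $W$ is a smooth function supported in $W$ whose $k$-th derivative is $O_k(|W|^{-k})$. For an interval $I$ with center $x_I$ let
$$w_I(x):=\big(1+|I|^{-2}(x-x_I)^2\big)^{-1}.$$
A function $\varphi$ has \emph{order} $k$ on $I$ if $|\varphi|\lesssim|I|^{-1}w_I^k$. If $I\subset J$, multiplication by the polynomial $w_J^{-1}$ lowers this order by one and does not enlarge the spectrum.

We freely use Khinchin's inequality, the Fefferman--Stein maximal inequality, and the $\ell^2$-valued form of Theorem \ref{thm:lp} for $d=1$. We need the latter in the following form. If $\Delta_n=\{y:\ 2^n\le|y|\le C2^n\}$, $\theta_i\in\R$ and $1<u<\infty$, then
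\begin{equation}\label{eq:vlp}
\Big\|\Big(\sum_{i,n}|\pi_{\theta_i+\Delta_n}g_i|^2\Big)^{1/2}\Big\|_u\lesssim\Big\|\Big(\sum_i|g_i|^2\Big)^{1/2}\Big\|_u .
\end{equation}

\part{Boundedness of the square functions}

\section{Reduction to model sums}

We begin by cutting the symbols into pieces with a rigid geometry. A set $\mathcal E\subset\R$ is \emph{$K$-lacunary} if, for some $a>0$, it is contained in the union of the \emph{shells} $\{aA^n\le|e|\le2aA^n\}$, $n\in\Z$, and has at most $K$ points in each shell.

\begin{definition}\label{def:elem}
Let $d\ge0$ and let $\mathcal E_1,\dots,\mathcal E_d$ be $K$-lacunary. Let $\mathcal C$ be a finite set of pairs $(e,s)$, with $e\in\mathcal E_1\times\dots\times\mathcal E_d$ and $s\in2^\Z$, such that
\begin{equation}\label{eq:sep}
|e_{k+1}|\le|e_k|/A\quad(1\le k<d),\qquad 1/s\le|e_d|/A .
\end{equation}
(There is no condition if $d=0$.) Assume that either $K=1$, or $d=1$ and
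\begin{equation}\label{eq:disj}
|e-e'|>A/s+A/s'\quad\text{for }(e,s),(e',s')\in\mathcal C\text{ with }e\ne e'.
\end{equation}
Put $[e]:=e_1+\dots+e_d$. An \emph{elementary symbol} of length $d$ and parameter $K$ is a sum of \emph{pieces}
$$m(u)=\sum_{(e,s)\in\mathcal C}\phi_{e,s}\big(s(u-[e])-v\big),$$
where $V\le|v|\le4V$ is fixed and the $\phi_{e,s}$ are bumps adapted to $[-\frac12,\frac12]$.
\end{definition}

For a bounded open interval $\omega$ take a Whitney partition of unity $\one_\omega=\sum_W\phi_W$. Here $\phi_W\ge0$ is a bump adapted to $W$, the intervals $W$ have bounded overlap, and $|W|\le\dist(W,\omega^c)\lesssim|W|$. By dominated convergence and Fatou's lemma, it suffices to consider finitely many of these bumps at a time.

\begin{lemma}\label{lem:dec}
Consider finitely many Whitney bumps of the intervals of a disjoint family $\Omega$.
\begin{enumerate}
\item If $\Omega=\Omega_d$, they can be cut into pieces forming $O(1)$ elementary symbols of parameter $1$ and length at most $d$.
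\item Suppose that each $\omega\in\Omega$ lies in a dyadic block, with at most $K$ in each block. Then the bumps can be cut into pieces forming $O(\log2K)$ elementary symbols of length $1$ and parameter $K$. In each of these, the pieces coming from one $\omega$ have the same $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $|W|\le\dist(W,[e])\lesssim|W|$, and define $s\in2^\Z$ by $V\le s\dist(W,[e])<2V$. Then a bump adapted to $W$ is a sum of $O(1)$ pieces attached to $(e,s)$, with $v\in\frac12\Z$. Only $O(1)$ Whitney intervals can lead to a given pair $(e,s)$. So we only have to choose $e$. For $W\subset\omega$, let $a$ be an endpoint of $\omega$ nearest to $W$, and let $\delta=\dist(W,a)$.

(1) Write $a=\sum\pm2^{n_k}$. List the numbers $2^{n_k}$ and $\delta$ in decreasing order, and cut the list wherever two consecutive entries have ratio larger than $10A$. Let $e_1,e_2,\dots$ be the signed sums of the groups which precede the group of $\delta$. Then $[e]\in Z_d$ and $|a-[e]|\lesssim\delta$, so $\delta\le\dist(W,[e])\lesssim\delta$. Each $e_k$ is a bounded odd multiple of the smallest entry $2^n$ of its group, and \eqref{eq:sep} follows. After sorting according to these odd integers and to $n$ modulo $\log_2A$, each $e_k$ ranges in a $1$-lacunary set.

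(2) By a finite splitting, we may assume that the blocks in use have the same sign and that their indices are congruent modulo $\log_2A$. Fix a block, of length $2^n$, and let $x_1<x_2<\dots$ be the endpoints of the intervals in it. Define the height of $x_k$ as the $2$-adic valuation of $k$. A set of consecutive endpoints has a unique highest element. Let $z(a,y)$ be the highest endpoint in $[a-y,a+y]$. As $y$ grows, the height of $z(a,y)$ increases whenever this point changes, which happens $O(\log2K)$ times.

Call $W$ regular if $10A\delta\le2^n$ and $z(a,\delta)=z(a,10A\delta)$, and then let $e$ be this point. We have $\delta\le\dist(W,e)\le2\delta$, so $A/s\le A\delta\le|e|/10$. Every other endpoint of the same height in the block is at distance at least $(10A-1)\delta>2A/s$ from $e$. Sort the regular intervals according to the height of $e$ and to the side of $\omega$ on which $a$ lies. Each class has all the required properties.

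Each $\omega$ has $O(\log2K)$ irregular intervals $W$. Cut $\phi_W$ into $O(1)$ bumps adapted to intervals $W'\subset W$ with $\delta\lesssim|W'|\le\delta/(10A)$, and choose $e$ at distance $|W'|$ from $W'$. Then $[e-A/s,e+A/s]\subset\omega$. We distribute these pieces into $O(\log2K)$ classes, each containing at most one piece from each $\omega$.
\end{proof}

\begin{proposition}\label{prop:elem}
Let $(p,q,r)$ be admissible, let $\epsilon>0$, and let $m$ be an elementary symbol of parameter $K$. Then
\begin{equation}\label{eq:scalar}
\|T_m(f,g)\|_r\lesssim K^{\frac12+\sigma+\epsilon}\|f\|_p\|g\|_q .
\end{equation}
If $d=1$ and $m=\sum_\omega m_\omega$ is a partition of the pieces such that those of each $m_\omega$ have the same $e$, then
\begin{equation}\label{eq:vector}
\Big\|\Big(\sum_\omega|T_{m_\omega}(f,g)|^2\Big)^{1/2}\Big\|_r\lesssim K^{\sigma+\epsilon}\|f\|_p\|g\|_q .
\end{equation}
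\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Lemma \ref{lem:dec}(1) and \eqref{eq:scalar} give the multiplier estimate of Theorem \ref{thm:A}. Khinchin's inequality then gives the square function estimate. Similarly, if $\Omega$ is as in Lemma \ref{lem:dec}(2), then
\begin{equation}\label{eq:step}
\Big\|\sum_{\omega\in\Omega}z_\omega T_{\one_\omega}(f,g)\Big\|_r\lesssim K^{\frac12+\sigma+\epsilon}\sup_\omega|z_\omega|\,\|f\|_p\|g\|_q .
\end{equation}
In Theorem \ref{thm:B}, the intervals contained in a dyadic block are handled by Lemma \ref{lem:dec}(2) and \eqref{eq:vector}. At most two of the other intervals meet a given block. For those we use \eqref{eq:step} with $K=2$ and Khinchin's inequality.
\end{proof}

We refer to \eqref{eq:scalar} and \eqref{eq:vector} as the \emph{scalar case} and the \emph{vector case}. We dualize with a function $f_3$, which in the vector case is a sequence $(f_{3,\omega})_\omega$ whose $\ell^2$ norm we denote by $|f_3|$. With
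$$\alpha=(\tfrac12,-\tfrac12,0),\qquad\beta=(1,1,-2),$$
the frequency of $f_j$ in $\int T_m(f_1,f_2)f_3$ is $\beta_j\big(\frac{\xi+\eta}2+\alpha_j(\xi-\eta)\big)$.

\begin{definition}
A \emph{tri-tile} is a triple $P=(I_P,t,e)$, where $I_P$ is a dyadic interval of length $s$, $(e,s)\in\mathcal C$ and $t\in(2s)^{-1}\Z$. Its \emph{windows} are
$$W_j(P):=t+\alpha_j[e]+s^{-1}[\alpha_jv-1,\alpha_jv+1],\qquad j=1,2,3.$$
A \emph{$j$-packet} for $P$ is a function of order at least $2$ on $I_P$ with spectrum in $\beta_jW_j(P)$.
\end{definition}

Multiply each piece of $m$ by a smooth partition of unity in $\frac{\xi+\eta}2$, subordinate to the intervals of length $1/s$ centered at the points $t$. In the term indexed by $(e,s,t)$ we may replace $f_j$ by a smooth frequency localization $g_j$ of $f_j$ to $\beta_jW_j(P)$. The term is then
$$\iiint k(y,y')g_1(x-y)g_2(x-y')g_3(x)\,dx\,dy\,dy',\qquad |k(y,y')|\lesssim s^{-2}\Big(1+\frac{|y|+|y'|}s\Big)^{-100}.$$
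It is bounded by a constant times $\sum_{|I|=s}|I|\prod_j\|w_I^{10}g_j\|_\infty$. Each value $w_I(x)^{10}g_j(x)$ is the inner product of $f_j$ with a $j$-packet of order $10$. It therefore suffices to estimate the model sums
$$\Lambda_\bP:=\sum_{P\in\bP}|I_P|\,a_1(P)a_2(P)a_3(P),\qquad a_j(P):=|\langle f_j,\varphi_{P,j}\rangle|,$$
uniformly over finite sets $\bP$ of tri-tiles and $j$-packets $\varphi_{P,j}$ of order $10$. In the vector case, $a_3(P)$ is formed with the component $f_{3,\omega}$ for which the piece $(e,s)$ belongs to $m_\omega$.

From now on $|f_j|\le\one_{E_j}$, and we set
$$D_j(I):=\frac1{|I|}\int_{E_j}w_I^5\le1 .$$
Let $K_*=K^{1/2}$ in the scalar case and $K_*=1$ in the vector case. Everything reduces to the following local estimate.

\begin{theorem}\label{thm:local}
Let $J_0$ be a dyadic interval containing all $I_P$, $P\in\bP$. Suppose that $D_j(I)\le\delta_j\le1$ for $I=J_0$ and for all $I=I_P$, and let $\delta=\min_j\delta_j$. For every $\epsilon>0$,
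$$\Lambda_\bP\lesssim K_*(K/\delta)^\epsilon(\delta_1\delta_2\delta_3)^{1/2}\min(1,K\delta)^{1/2}|J_0| .$$
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:elem}]
Let $E_1,E_2,E$ have finite positive measure, except that $E_1=\R$ if $p=\infty$ and $E_2=\R$ if $q=\infty$. Put $x_j=|E_j|/|E|$ and
$$U:=\{M\one_{E_1}>Cx_1\}\cup\{M\one_{E_2}>Cx_2\},\qquad E_3:=E\setminus U,$$
with $C$ so large that $|E_3|\ge|E|/2$. If $R=1+\dist(I,U^c)/|I|$, then $D_j(I)\lesssim Rx_j$ for $j=1,2$, and $D_3(I)\lesssim R^{-9}$.

Sort the tri-tiles according to the numbers $\delta_j\in2^{\Z}$ with $\delta_j/2<D_j(I_P)\le\delta_j$. For a nonempty class we have
$$y:=\min(x_1/\delta_1,x_2/\delta_2)\gtrsim\delta_3^{1/9}.$$
The maximal intervals of the class lie in each of the sets $\{M\one_{E_j}\gtrsim\delta_j\}$. Their total length is thus at most a constant times
$$|E|\min(y,1/\delta_3)\lesssim|E|\,y^{1/r}\delta_3^{-\max(1-\frac1r,\frac12)}\le|E|\Big(\frac{x_1}{\delta_1}\Big)^{1/p}\Big(\frac{x_2}{\delta_2}\Big)^{1/q}\delta_3^{-\max(1-\frac1r,\frac12)}.$$
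The lower bound on $y$ is used here only when $r<1$.

Let $\vartheta_j$ be the $j$-th term in the definition of $\sigma$, increased by $2\epsilon$. For small $\epsilon$ we have $\sum\vartheta_j\le\frac12$, so $\min(1,K\delta)^{1/2}\le\prod_j(K\delta_j)^{\vartheta_j}$. By Theorem \ref{thm:local}, the class contributes at most a constant times
$$K_*K^{\sigma+7\epsilon}(\delta_1\delta_2\delta_3)^\epsilon\,|E_1|^{1/p}|E_2|^{1/q}|E|^{1-1/r}.$$
This is summable, and we obtain the restricted weak type estimate at every admissible point. Since $\sigma$ is continuous, the multilinear Marcinkiewicz theorem, which applies to sub-bilinear operators \cite{GLLZ}, gives the strong type estimate. If $p$ or $q$ is infinite, we fix the bounded function and use the linear Marcinkiewicz theorem.
\end{proof}

\section{Analysis of the model sums}

We treat the scalar case, and describe the changes for the vector case at the end. Recall that either $K=1$ or $d=1$.

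\begin{definition}
A \emph{type} is an element $\bi=(i_1,\dots,i_d)$ of $\{1,2,3\}^d$. For a tri-tile $P$ let $\xi_\bi(P):=t+\sum_k\alpha_{i_k}e_k$. The \emph{tent} of type $\bi$ with top $(J,\tau)$, where $J$ is dyadic and $\tau\in\R$, is
$$\bT_\bi(J,\tau):=\{P:\ I_P\subset J,\ |I_P|\,|\xi_\bi(P)-\tau|\le4V\}.$$
Its \emph{length} is $|J|$.
\end{definition}

The following notation depends on a type $\bi$ and an index $j\in\{1,2,3\}$. Let
$$S:=\{k:i_k\ne j\},\qquad\ell:=\#S,\qquad b_\ell:=3+\ell,\qquad\gamma_k:=\alpha_j-\alpha_{i_k}.$$
We call $\ell$ the \emph{rank} and $c(P):=(e_k)_{k\in S}$ the \emph{component} of $P$. We write $\bi'\prec\bi$ if $\bi'$ is obtained from $\bi$ by changing one or more of the entries $i_k$, $k\in S$, into $j$. Setting
$$\nu(P,\tau):=|I_P|(\xi_\bi(P)-\tau)+\alpha_jv,$$
we have
\begin{equation}\label{eq:window}
W_j(P)=\tau+\sum_{k\in S}\gamma_ke_k+|I_P|^{-1}[\nu(P,\tau)-1,\nu(P,\tau)+1],
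\end{equation}
and $|\nu(P,\tau)|\le6V$ on $\bT_\bi(J,\tau)$. Since $\frac12\le|\gamma_k|\le1$ on $S$, \eqref{eq:sep} shows that
\begin{equation}\label{eq:lead}
\tfrac13|e_k|\le\Big|\sum_{l\in S''}\gamma_le_l+y\Big|\le\tfrac32|e_k|
\quad\text{if }S''\subset S,\ k=\min S'',\ |y|\le\frac{8V}{|I_P|}.
\end{equation}

\begin{definition}
An \emph{$(\bi,j)$-tree} with top $(J,\tau)$ is a set $T\subset\bT_\bi(J,\tau)$ on which $|\nu(P,\tau)|\ge b_\ell$ and the map $P\mapsto(I_P,c(P))$ is injective. For any set $T$ of tri-tiles put $\Sigma_T:=\sum_{P\in T}a_j(P)^2\one_{I_P}$. We define
$$\size_{\bi,j}(\bP):=\sup\Big(\frac1{|J|}\int\Sigma_T\Big)^{1/2},\qquad\energy_j(J_0):=\|f_jw_{J_0}^5\|_2,$$
the supremum being over the $(\bi,j)$-trees $T\subset\bP$ and their tops $(J,\tau)$.
\end{definition}

Note that $\energy_j(J)^2\le D_j(J)|J|\le|J|$.

\subsection{The size estimate}

In this subsection and the next, $j$ is fixed and we write $f$, $a$, $\varphi_P$ for $f_j$, $a_j$, $\varphi_{P,j}$.

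If $T\subset\bP$ is a tree, so is $\{P\in T:I_P\subset I\}$, with top interval $I$. Expanding the power of $\Sigma_T$ and summing over the smallest interval first, we get the John--Nirenberg inequality
\begin{equation}\label{eq:jn}
\int\Sigma_T^u\le u!\,\size_{\bi,j}(\bP)^{2u-2}\int\Sigma_T,\qquad u=1,2,\dots
\end{equation}

\begin{lemma}\label{lem:sq}
Let $T$ be an $(\bi,j)$-tree, let $\psi_P$ be $j$-packets and let $1<u<\infty$. Then
\begin{equation}\label{eq:ana}
\Big\|\Big(\sum_{P\in T}|\langle g,\psi_P\rangle|^2\one_{I_P}\Big)^{1/2}\Big\|_u\lesssim K^{\ell/2}\|g\|_u,
\end{equation}
and for $u=2$ the factor $K^{\ell/2}$ can be omitted. For every partition $(T_i)$ of $T$,
\begin{equation}\label{eq:syn}
\Big\|\Big(\sum_i\Big|\sum_{P\in T_i}|I_P|z_P\psi_P\Big|^2\Big)^{1/2}\Big\|_u\lesssim K^{\ell/2}\Big\|\Big(\sum_{P\in T}|z_P|^2\one_{I_P}\Big)^{1/2}\Big\|_u .
\end{equation}
\end{lemma}

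\begin{proof}
The tri-tiles of $T$ with component $c$ and scale $s$ have disjoint intervals. By \eqref{eq:window}, their packets have spectrum in
$$B_{c,s}:=\beta_j\Big(\tau+\sum_{k\in S}\gamma_ke_k+\{1/s\le|y|\le7V/s\}\Big).$$
Hence the square function in \eqref{eq:ana} is $\lesssim(\sum_{c,s}(M\pi_{B_{c,s}}g)^2)^{1/2}$, and the Fefferman--Stein inequality removes $M$.

If $K=1$, we apply \eqref{eq:vlp} $\ell+1$ times. We sum first in $s$, and then in the $e_k$, $k\in S$, in decreasing order of $k$. At each step \eqref{eq:lead} provides the required lacunary annuli. If $K>1$, we split $\mathcal E_1$ into $K$ sets which are $1$-lacunary. In that case the sets $B_{c,s}$ also have bounded overlap, by \eqref{eq:disj}, which gives the statement for $u=2$. Finally, \eqref{eq:syn} follows from \eqref{eq:ana} by duality and Khinchin's inequality.
\end{proof}

\begin{proposition}\label{prop:size}
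If $D_j(I_P)\le\delta_j\le1$ for all $P\in\bP$, then for every $\epsilon>0$
$$\size_{\bi,j}(\bP)\lesssim\min\big(\delta_j^{1/2},K^{\ell/2}\delta_j^{1-\epsilon}\big).$$
In particular all sizes are $O(1)$.
\end{proposition}

\begin{proof}
Let $\lambda$ be the size. It is attained by a tree $T$ whose top interval $J$ is one of the $I_P$. We have $\int\Sigma_T=\lambda^2|J|$, and $\int\Sigma_T^2\le2\lambda^4|J|$ by \eqref{eq:jn}. H\"older's inequality gives $\lambda^u|J|\lesssim\int\Sigma_T^{u/2}$ for $1<u\le2$. Now use \eqref{eq:ana} with $g=fw_J^5$ and $\psi_P=w_J^{-5}\varphi_P$, once for $u=2$ and once for $u$ close to $1$.
\end{proof}

\subsection{The energy estimate}

A \emph{forest} is a finite sequence of $(\bi,j)$-trees $T_\kappa$ with tops $(J_\kappa,\tau_\kappa)$ such that
\begin{itemize}
\item $\nu(P,\tau_\kappa)\ge b_\ell$ for $P\in T_\kappa$;
\item if $\kappa<\kappa'$, then $\tau_\kappa\ge\tau_{\kappa'}$ and $T_{\kappa'}\cap\bT_\bi(J_\kappa,\tau_\kappa)=\emptyset$.
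\end{itemize}
These properties survive the deletion of trees or of tri-tiles. All that follows applies equally to reflected forests, in which $\nu\le-b_\ell$ and the $\tau_\kappa$ increase. The next two lemmas adapt the strong disjointness argument of \cite{LT1,MTT}.

\begin{lemma}\label{lem:disj}
In a forest the following holds.
\begin{enumerate}
\item If $P\in T_{\kappa'}$ and $|\nu(P,\tau_\kappa)|<b_\ell$, then $I_P\not\subset J_\kappa$.
\item Given $x,\theta\in\R$, there are $O(1)$ pairs $(\kappa,I)$ such that $x\in I$ and some $P\in T_\kappa$ satisfies $I_P=I$ and $|\nu(P,\theta)|\le b_\ell-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\nu(P,\tau_\kappa)<\nu(P,\tau_{\kappa'})$, we have $\tau_\kappa>\tau_{\kappa'}$, so $\kappa<\kappa'$. Also $|I_P||\xi_\bi(P)-\tau_\kappa|\le b_\ell+2V\le4V$. As $P\notin\bT_\bi(J_\kappa,\tau_\kappa)$, the claim follows.

(2) Consider two such pairs, with tri-tiles $P\in T_\kappa$ and $P'\in T_{\kappa'}$. We have $|\tau_\kappa-\theta|\le7V/|I|$. If $|I'|\le|I|/(20V)$, then $|\nu(P',\tau_\kappa)|<b_\ell$ and $I'\subset J_\kappa$, contrary to (1). So only $O(1)$ intervals occur.

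Suppose now that $I=I'$ and $\kappa<\kappa'$. Then $\nu(P',\tau_\kappa)\ge\nu(P,\tau_\kappa)-2b_\ell\ge-b_\ell$. Therefore
$$-4V\le|I|(\xi_\bi(P')-\tau_\kappa)\le|I|(\xi_\bi(P')-\tau_{\kappa'})\le4V .$$
Thus $P'\in\bT_\bi(J_\kappa,\tau_\kappa)$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:orth}
Let $\bQ$ be the union of a forest, with $\size_{\bi,j}(\bQ)\le\lambda$. Let $\psi_P$ be $j$-packets, let $|z_P|\le a(P)$, and put $\Phi_c:=\sum_{P\in\bQ,\,c(P)=c}|I_P|z_P\psi_P$. Then
$$\sum_c\|\Phi_c\|_2^2\lesssim\lambda^2\sum_\kappa|J_\kappa| .$$
\end{lemma}

\begin{proof}
Only pairs $P,P'$ with the same component and intersecting windows contribute. Given $P$ and an interval $I'$ of the same length as $I_P$, there are $O(1)$ such $P'$ with $I_{P'}=I'$, by Lemma \ref{lem:disj}(2). We use Schur's test at each scale and the Cauchy--Schwarz inequality between scales. The pairs whose scales differ by a factor at most $20V$ then contribute $\lesssim\sum|I_P||z_P|^2\le\lambda^2\sum|J_\kappa|$.

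Let now $P\in T_\kappa$ and $|I_{P'}|<|I_P|/(20V)$. By \eqref{eq:window}, $|\nu(P',\tau_\kappa)|\le2$. For fixed $\kappa$, Lemma \ref{lem:disj} shows that the intervals of the pairs $(\kappa',I')$ which occur are disjoint from $J_\kappa$ and have bounded overlap. Moreover
$$|I_P||I_{P'}||\langle\psi_P,\psi_{P'}\rangle|\lesssim\int_{I_{P'}}w_{I_P}.$$
For fixed $(\kappa,I)$ and $(\kappa',I')$, the sum of $|z_Pz_{P'}|$ over the common component is at most $\lambda^2$, by the Cauchy--Schwarz inequality. So these pairs contribute at most a constant times
$$\lambda^2\sum_\kappa\sum_{I\subset J_\kappa}\int_{\R\setminus J_\kappa}w_I\lesssim\lambda^2\sum_\kappa|J_\kappa| .\qedhere$$
\end{proof}

Different functions $\Phi_c$ need not be orthogonal. The next proposition shows that this costs little once the sizes of lower rank are slightly smaller.

\begin{proposition}\label{prop:energy}
For every $\epsilon\in(0,1]$ there is $c_\epsilon\in(0,1]$ with the following property. Suppose that all intervals of $\bP$ lie in a dyadic interval $J_0$, that $\size_{\bi,j}(\bP)\le\lambda$, and that
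\begin{equation}\label{eq:hyp}
\size_{\bi',j}(\bP)\le\lambda':=c_\epsilon K^{-1/2}(\lambda/K)^\epsilon\lambda\qquad\text{for all }\bi'\prec\bi .
\end{equation}
Then there are tents of type $\bi$, of total length
$$\lesssim K^\ell\log^C(2+K/\lambda)\,\lambda^{-2}\energy_j(J_0)^2,$$
whose removal from $\bP$ leaves a set with $\size_{\bi,j}\le\lambda/2$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:size} we may assume $\lambda\lesssim1$. Among the trees with $J\subset J_0$, $\nu\ge b_\ell$ and
\begin{equation}\label{eq:heavy}
\int\Sigma_T\ge\lambda^2|J|/8,
\end{equation}
select one with $\tau$ maximal. Remove the whole tent $\bT_\bi(J,\tau)$, and repeat as long as possible. Then do the same with $\nu\le-b_\ell$ and $\tau$ minimal. What remains has size at most $\lambda/2$. The selected trees form a forest and a reflected forest, and it suffices to estimate $\sum|J_\kappa|$ for the first.

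We argue by induction on $\ell$. If $\ell=0$ there is only one component. Take $z_P=\langle f,\varphi_P\rangle$ and $\psi_P=w_{J_0}^{-5}\varphi_P$ in Lemma \ref{lem:orth}. Then
\begin{equation}\label{eq:bessel}
\frac{\lambda^2}8\sum|J_\kappa|\le\langle fw_{J_0}^5,\Phi\rangle\lesssim\energy_j(J_0)\,\lambda\Big(\sum|J_\kappa|\Big)^{1/2},
\end{equation}
as required.

Let $\ell\ge1$, and let $N=\lceil C_1(2+K/\lambda)^3\rceil$, where $C_1$ is large. In particular $N\ge K$. Consider any subfamily of the selected trees whose top intervals lie in a dyadic interval $J$ and satisfy $\mathcal N:=\sum\one_{J_\kappa}\le N$. We claim that for this subfamily
\begin{equation}\label{eq:claim}
X:=\sum|J_\kappa|\le C_2K(\log N)^{C_2}\lambda^{-2}\energy_j(J)^2,
\end{equation}
where $C_2$ does not depend on $C_1$, provided that $c_\epsilon$ is small in terms of $C_1$ and $\epsilon$.

This suffices. Indeed, for $C_1$ large the right side of \eqref{eq:claim} is at most $N|J|/2$. Order all the top intervals by inclusion, breaking ties by the index. Let the $g$-th generation consist of those with at least $gN$ and fewer than $(g+1)N$ ancestors, and let $X_g$ be its total length. Each generation has overlap at most $N$. The maximal intervals of generation $g+1$ have total length at most $X_g/N$, so \eqref{eq:claim} gives $X_{g+1}\le X_g/2$. Hence $\sum X_g\le2X_0$, and we apply \eqref{eq:claim} with $J=J_0$.

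We prove \eqref{eq:claim} in three steps. Let $\bQ$ be the union of the trees of the subfamily.

\medskip
\noindent\emph{Step 1: critical scales.}
Let $n_x(\theta,y)$ be the number of $\kappa$ with $x\in J_\kappa$ and $|\tau_\kappa-\theta|\le y$. Say that a number $e\in\mathcal E_k$ is \emph{critical} for $(x,\theta)$ if
$$n_x(\theta,2|e|)\ge\max\big(1,2n_x(\theta,|e|/8)\big).$$
Since $n_x\le N$, only $O(K\log N)$ numbers are critical for a given $(x,\theta)$. We shall use the following observation.
\begin{quote}
$(\ast)$ If $x\in J_\kappa$ and $|e|/3\le|\theta-\tau_\kappa|\le3|e|/2$, then $e$ is critical for $(x,\tau_\kappa)$ or for $(x,\theta)$.
\end{quote}
Indeed, the balls of radius $|e|/8$ about $\tau_\kappa$ and $\theta$ are disjoint, and both lie within distance $2|e|$ of either point. The point whose ball has the smaller count has the stated property.

For $P\in T_\kappa$ and $x\in I_P$, call $(P,x)$ \emph{bad} if some $e_k$, $k\in S$, is critical for $(x,\tau_\kappa)$, and \emph{good} otherwise. For $k\in S$ and $e\in\mathcal E_k$ let $T_{\kappa,k,e}:=\{P\in T_\kappa:e_k=e\}$. This is an $(\bi',j)$-tree with top $(J_\kappa,\tau_\kappa+\gamma_ke)$, where $\bi'$ is $\bi$ with $i_k$ changed into $j$. Fix an integer $u\ge2/\epsilon$. By \eqref{eq:jn} and \eqref{eq:hyp},
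$$\int\sup_e\Sigma_{T_{\kappa,k,e}}\le|J_\kappa|^{1-\frac1u}\Big(\sum_e\int\Sigma_{T_{\kappa,k,e}}^u\Big)^{1/u}\lesssim(\lambda'/\lambda)^{2-\frac2u}\lambda^2|J_\kappa| .$$
So the contribution of the bad pairs to $\int\Sigma_\bQ$ is at most a constant times
$$K\log N\,(\lambda'/\lambda)^{2-\frac2u}\lambda^2X\lesssim c_\epsilon(\lambda/K)^{\epsilon/2}\log N\cdot\lambda^2X .$$
We choose $c_\epsilon$ so that this contribution is at most $\lambda^2X/16$.

\medskip
\noindent\emph{Step 2: intermediate coefficients.}
Put $\eta_{\ell-1}=N^{-6}\lambda$ and $\eta_{l-1}=c_1K^{-3/2}\eta_l^2$, where $c_1$ is the constant for $\epsilon=1$ in ranks below $\ell$. All these numbers are at least $N^{-C}$. Go through the types $\bi'\prec\bi$ in increasing order of their rank $\ell'$. For each, apply the induction hypothesis repeatedly, with $\epsilon=1$, until $\size_{\bi',j}\le\eta_{\ell'}$.

This splits $\bQ$ into a remainder $\mathbf R$, with $\size_{\bi',j}(\mathbf R)\le N^{-6}\lambda$ for all $\bi'\prec\bi$, and $O(\log N)$ sets $\bQ'$. Each $\bQ'$ satisfies $\size_{\bi',j}(\bQ')\le\eta$ for some $\bi'\prec\bi$ and some $\eta$, and is covered by tents $\bT_{\bi'}(J'_\mu,\theta_\mu)$ with
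\begin{equation}\label{eq:cover}
\eta^2\sum_\mu|J'_\mu|\lesssim(\log N)^C\energy_j(J)^2 .
\end{equation}
Here we used that $K^{\ell'}=1$.

Fix $\bQ'$, $\mu$ and $x\in J'_\mu$. Let $k_1<k_2<\dots$ be the places where $\bi'$ differs from $\bi$. Suppose that $P\in T_\kappa\cap\bQ'\cap\bT_{\bi'}(J'_\mu,\theta_\mu)$ and that $(P,x)$ is good. Then
$$\Big|\theta_\mu-\tau_\kappa-\sum_l\gamma_{k_l}e_{k_l}\Big|\le8V/|I_P| .$$
By \eqref{eq:lead} and $(\ast)$, the number $e_{k_1}$ is critical for $(x,\theta_\mu)$, the number $e_{k_2}$ is critical for $(x,\theta_\mu-\gamma_{k_1}e_{k_1})$, and so on. Hence $(e_{k_l})_l$ takes $O(K(\log N)^d)$ values.

Fix one of these values, and put $\theta=\theta_\mu-\sum_l\gamma_{k_l}e_{k_l}$. For the tri-tiles concerned, $\xi_{\bi'}(P)-\theta_\mu=\xi_\bi(P)-\theta$. We estimate their contribution to $\Sigma_{\bQ'}(x)$ in two parts.

Those with $|\nu(P,\theta)|<b_{\ell'}\le b_\ell-1$ come from $O(1)$ pairs $(\kappa,I)$, by Lemma \ref{lem:disj}(2). For each pair they form an $(\bi',j)$-tree with top interval $I$. So they contribute $O(\eta^2)$.

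Among the others, only $O(1)$ have a given interval and a given $\bi'$-component. This follows from Lemma \ref{lem:disj}(2), applied at $O(V)$ points near $\theta$, and from the injectivity in the definition of a tree. So they contribute $O(\Sigma_{T'_\mu}(x))$, where $T'_\mu\subset\bQ'$ is the $(\bi',j)$-tree with top $(J'_\mu,\theta_\mu)$ obtained by taking, for each interval and each $\bi'$-component, an eligible tri-tile with $a(P)$ maximal. This tree depends neither on $x$ nor on the fixed value.

We integrate in $x$, use $\int\Sigma_{T'_\mu}\le\eta^2|J'_\mu|$ and \eqref{eq:cover}, and sum over the sets $\bQ'$. The good pairs with $P\notin\mathbf R$ contribute $\lesssim K(\log N)^C\energy_j(J)^2$ to $\int\Sigma_\bQ$.

\medskip
\noindent\emph{Step 3: small coefficients.}
Let $z_P=\langle f,\varphi_P\rangle$, $\psi_P=w_J^{-5}\varphi_P$, and $\Phi=\sum_{P\in\mathbf R}|I_P|z_P\psi_P=\sum_c\Phi_c$. Then $\int\Sigma_{\mathbf R}\le\energy_j(J)\|\Phi\|_2$. We show that
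\begin{equation}\label{eq:Phi}
\|\Phi\|_2^2\lesssim K\lambda^2X .
\end{equation}
Expand the square. The pairs of components whose corresponding entries lie in the same shells contribute at most $K\sum_c\|\Phi_c\|_2^2\lesssim K\lambda^2X$, by Lemma \ref{lem:orth}. For any other pair, let $k\in S$ be the first place where the shells differ. The entries before $k$ then coincide, because $K=1$ or $d=1$. We denote their list by $c^\circ$.

Fix $k$. Let $\Phi_{\kappa,c^\circ,e}$ be the part of $\Phi$ coming from the $P\in T_\kappa$ with earlier entries $c^\circ$ and with $e_k=e$. Let $\Phi^{<n}_{\kappa,c^\circ}$ be the sum of these functions over the $e$ in shells of index less than $n$. We have to sum the products $\langle\Phi_{\kappa,c^\circ,e},\Phi^{<n}_{\kappa',c^\circ}\rangle$, where $e$ lies in the $n$-th shell.

By \eqref{eq:window} and \eqref{eq:sep}, such a product vanishes unless $|e|/4\le|\tau_\kappa-\tau_{\kappa'}|\le2|e|$. So \emph{the pair $(\kappa,\kappa')$ determines $n$}. The sum is therefore bounded by $\int(\sum_\kappa G_\kappa)(\sum_\kappa H_\kappa)$, where
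$$G_\kappa:=K\sup_e\Big(\sum_{c^\circ}|\Phi_{\kappa,c^\circ,e}|^2\Big)^{1/2},\qquad H_\kappa:=\Big(\sum_{c^\circ}\sup_n|\Phi^{<n}_{\kappa,c^\circ}|^2\Big)^{1/2}.$$
The functions $w_{J_\kappa}^{-1}\psi_P$, $P\in T_\kappa$, are still $j$-packets. By \eqref{eq:syn} and \eqref{eq:jn}, applied to the trees $T_{\kappa,k,e}\cap\mathbf R$ of rank $\ell-1$,
$$\|w_{J_\kappa}^{-1}G_\kappa\|_4^4\lesssim K^4\sum_e\int\Sigma_{T_{\kappa,k,e}\cap\mathbf R}^2\lesssim(KN^{-3}\lambda)^4|J_\kappa| .$$
Next, by \eqref{eq:lead}, $w_{J_\kappa}^{-1}\Phi^{<n}_{\kappa,c^\circ}$ is a smooth frequency truncation of $w_{J_\kappa}^{-1}\sum_e\Phi_{\kappa,c^\circ,e}$. It is thus dominated by the maximal function of the latter, and \eqref{eq:syn} gives
$$\|w_{J_\kappa}^{-1}H_\kappa\|_2^2\lesssim K\lambda^2|J_\kappa| .$$
For $h\ge0$, H\"older's inequality now yields
$$\sum_\kappa\int G_\kappa h\lesssim KN^{-3}\lambda\int\mathcal N\,M_{4/3}h,\qquad\sum_\kappa\int H_\kappa h\lesssim K^{1/2}\lambda\int\mathcal N\,M_2h .$$
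Since $M_{4/3}$ is bounded on $L^{3/2}$ and $M_2$ is bounded on $L^3$, we obtain
$$\Big\|\sum G_\kappa\Big\|_3\Big\|\sum H_\kappa\Big\|_{3/2}\lesssim K^{3/2}N^{-3}\lambda^2\|\mathcal N\|_3\|\mathcal N\|_{3/2}\le K^{3/2}N^{-2}\lambda^2X\le\lambda^2X .$$
This proves \eqref{eq:Phi}.

\medskip
Combining the three steps with \eqref{eq:heavy}, we get
$$\frac{\lambda^2X}8\le\frac{\lambda^2X}{16}+CK(\log N)^C\energy_j(J)^2+C\energy_j(J)(K\lambda^2X)^{1/2},$$
and \eqref{eq:claim} follows.
\end{proof}

\begin{corollary}\label{cor:energy}
Let $0<\lambda\le1$ and $\epsilon>0$, and suppose that all intervals of $\bP$ lie in $J_0$. There are tents, of total length $\lesssim(K/\lambda)^\epsilon\lambda^{-2}\energy_j(J_0)^2$, after whose removal $\size_{\bi,j}\le K^{\ell/2}\lambda$ for every type $\bi$.
\end{corollary}

\begin{proof}
Put $\lambda_d=K^{d/2}\lambda$ and $\lambda_{\ell-1}=c_{\epsilon'}K^{-1/2}(\lambda_\ell/K)^{\epsilon'}\lambda_\ell$. Then
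$$(\lambda/K)^{C\epsilon'}K^{\ell/2}\lambda\lesssim\lambda_\ell\le K^{\ell/2}\lambda .$$
Go through the types in increasing order of rank, and apply Proposition \ref{prop:energy} at successive dyadic levels until $\size_{\bi,j}\le\lambda_\ell$. The resulting bounds form a geometric series, which gives the statement for $\epsilon'$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

We first estimate a single tent.

\begin{proposition}\label{prop:tent}
If $\bP\subset\bT_\bi(J,\tau)$, then $\Lambda_\bP\lesssim|J|\prod_{j=1}^3\size_{\bi,j}(\bP)$.
\end{proposition}

\begin{proof}
We write $c_j$ and $\nu_j$ to display the dependence on $j$. Let $F_j(I,c)$ be the maximum of $a_j(P)$ over the $P\in\bP$ with $I_P=I$ and $c_j(P)=c$. Let $F'_j(I,c)$ be the same maximum under the extra condition $|\nu_j(P,\tau)|\ge b_d$. An empty maximum is zero. By the definition of size,
$$\sum_I|I|\,\|F'_j(I,\cdot)\|_{\ell^2}^2\le\size_{\bi,j}(\bP)^2|J| .$$
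The tri-tiles with $I_P=I$ and $|\nu_j(P,\tau)|<b_d$ are eligible for a tree with top $(I,\tau+2b_d/|I|)$. Hence also $\|F_j(I,\cdot)\|_{\ell^2}\lesssim\size_{\bi,j}(\bP)$.

The three numbers $\nu_j(P,\tau)$ differ by at least $|v|/2\ge2b_d$, so at least two of them have modulus at least $b_d$. The tent contains $O(1)$ tri-tiles with given $(I,e)$. Finally, each $e_k$ occurs in exactly two of the three components. We group the $e_k$ according to the value of $i_k$ and use the Loomis--Whitney inequality
$$\sum_{x,y,z}F(y,z)G(x,z)H(x,y)\le\|F\|_{\ell^2}\|G\|_{\ell^2}\|H\|_{\ell^2}.$$
This gives
$$\Lambda_\bP\lesssim\sum_{j=1}^3\sum_I|I|\,\|F_j(I,\cdot)\|_{\ell^2}\prod_{j'\ne j}\|F'_{j'}(I,\cdot)\|_{\ell^2},$$
and the Cauchy--Schwarz inequality in $I$ ends the proof.
\end{proof}

\noindent\textbf{The scalar case.}
Let $\bP_0=\bP$. For $n\ge1$, obtain $\bP_n$ from $\bP_{n-1}$ by applying Corollary \ref{cor:energy} for $j=1,2,3$, with $\lambda=2^{-n}\delta_j^{1/2}$. Then $\bP_{n-1}\setminus\bP_n$ is covered by tents of total length $\lesssim(2^nK/\delta)^\epsilon4^n|J_0|$. Tri-tiles which are never removed contribute nothing. Together with Proposition \ref{prop:size}, the construction gives
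\begin{equation}\label{eq:sizes}
\size_{\bi,j}(\bP_{n-1})\lesssim\delta_j^{1/2}\min\big(1,\,K^{\ell/2}2^{-n},\,K^{\ell/2}\delta_j^{1/2-\epsilon}\big).
\end{equation}
For a fixed type, the factor $K^{\ell/2}$ equals $1$ for one index $j$ and $K^{1/2}$ for the other two. Therefore
\begin{equation}\label{eq:prod}
4^n\prod_{j=1}^3\size_{\bi,j}(\bP_{n-1})\lesssim K_*\,\delta^{-\epsilon}(\delta_1\delta_2\delta_3)^{1/2}\min(1,K\delta,K4^{-n})^{1/2}.
\end{equation}
We apply Proposition \ref{prop:tent} to each tent and sum over $n$, separately for $2^n\le K/\delta$ and for $2^n>K/\delta$. This proves Theorem \ref{thm:local}, with $3\epsilon$ in place of $\epsilon$.

\medskip
\noindent\textbf{The vector case.}
Here $d=1$, and we use only the types $1$ and $2$. Nothing changes for $j=1,2$. The only type below another one is then $j$ itself, so no tent of type $3$ is ever selected. For $j=3$, both sizes obey the estimates of rank zero, for the following reasons.

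First, each $f_{3,\omega}$ is attached to a single $e$. One application of \eqref{eq:vlp} thus proves \eqref{eq:ana} without the factor $K^{\ell/2}$, and the same improvement holds in Proposition \ref{prop:size}.

Second, let $\Phi_\omega$ be the part of $\Phi$ coming from the pieces of $m_\omega$. Lemma \ref{lem:orth}, averaged over random signs depending on $\omega$, gives $\sum_\omega\|\Phi_\omega\|_2^2\lesssim\lambda^2\sum|J_\kappa|$. So \eqref{eq:bessel} holds, with $\sum_\omega\langle f_{3,\omega}w_{J_0}^5,\Phi_\omega\rangle$ in the middle. Hence the sizes of $f_3$ can be reduced to $\lambda$ by removing tents of types $1$ and $2$ of total length $\lesssim\lambda^{-2}\energy_3(J_0)^2$.

Consequently the factor $K^{1/2}$ appears in \eqref{eq:sizes} for only one index $j$. Thus \eqref{eq:prod} holds with $K_*=1$, and we conclude as before. \qed

\part{Applications}

\section{Bilinear Marcinkiewicz multipliers}

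\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\|m\|_{(\rho)}\le1$. We use the decomposition of \cite{CRS}. On a dyadic block, let $h(u)\in[0,1]$ be the $\rho$-th power of the $\rho$-variation of $m$ to the left of $u$. Then $h$ is nondecreasing and $|m(u)-m(u')|^\rho\le|h(u)-h(u')|$.

On each interval $\{i2^{-k}\le h<(i+1)2^{-k}\}$, replace $m$ by one of its values there. Doing this in every block defines a function $m_k$ with $\|m-m_k\|_\infty\le2^{-k/\rho}$. Set $m_{-1}=0$. Then $m_k-m_{k-1}$ has $O(2^k)$ steps in each block and is $O(2^{-k/\rho})$. By \eqref{eq:step}, its operator has norm
$$\lesssim2^{k(\frac12+\sigma+\epsilon-\frac1\rho)}.$$
For small $\epsilon$ this decays geometrically. Summing over $k$, with the $r$-triangle inequality if $r<1$, proves the estimate. For $\rho=1$ the condition reads $\sigma<\frac12$, which holds for all admissible exponents.

For the last assertion we test on chirps, in the spirit of \cite{F,MTT2}. Let
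$$m(u):=u^{-1}e^{iu^2}\one_{[1,\infty)}(u).$$
On $[2^n,2^{n+1}]$, $n\ge0$, we have $|m(u)-m(u')|\lesssim\min(2^{-n},|u-u'|)$. Hence $|m(u)-m(u')|^2\lesssim2^{-n}|u-u'|$, and $\|m\|_{(2)}<\infty$.

Let $\widehat f(\xi)=e^{-2z\xi^2}$ with $z=R^{-2}+i$. Since $2\xi^2+2\eta^2=(\xi-\eta)^2+(\xi+\eta)^2$,
$$T_m(f,f)=\frac{\int m(u)e^{-zu^2}du}{\int e^{-zu^2}du}\,f^2 .$$
As $R\to\infty$, the numerator $\int_1^\infty e^{-u^2/R^2}\frac{du}u$ grows like $\log R$, while the denominator $(\pi/z)^{1/2}$ stays bounded. Since $|f|$ is a Gaussian, the ratio $\|f^2\|_r/(\|f\|_p\|f\|_q)$ does not depend on $R$. So $T_m$ is unbounded.
\end{proof}

\section{Lacunary modulations of the bilinear Hilbert transform}

We use Lacey's theorem \cite{L2}: for finite admissible exponents, the operators
$$\sup_{a>0}\frac1a\int_{|y|<a}|f(x-y)g(x+y)|\,dy\qquad\text{and}\qquad\sup_{0<a<a'}\Big|\int_{a<|y|<a'}f(x-y)g(x+y)\frac{dy}y\Big|$$
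map $L^p\times L^q$ into $L^r$.

\begin{corollary}\label{cor:max}
Let $(N_k)_{k\in\Z}$ be positive numbers with $\inf_kN_{k+1}/N_k>1$. For finite admissible exponents,
$$\Big\|\sup_k\Big|\mathrm{p.v.}\int f(x-y)g(x+y)e^{iN_ky}\frac{dy}y\Big|\Big\|_{L^r(dx)}\le C\|f\|_p\|g\|_q .$$
\end{corollary}

\begin{proof}
Choose $\psi\in\mathcal S(\R)$ with $\psi(0)=1$ and spectrum in $[\frac12,1]$. We have
$$|\psi(Ny)-\one_{|y|<1/N}|/|y|\lesssim N(1+N|y|)^{-2}.$$
So the supremum of the operators with kernels $\psi(N_ky)/y$ is controlled by Lacey's theorem.

The remaining kernel $(e^{iN_ky}-\psi(N_ky))/y$ has a Fourier transform $m_k$ which is supported in $[N_k/2,N_k]$ and has total variation $O(1)$. Thus $\|\sum_k\pm m_k\|_{(1)}\le C$ for every choice of signs. By Theorem \ref{thm:C} and Khinchin's inequality, $(\sum_k|T_{m_k}(f,g)|^2)^{1/2}$ satisfies the required estimate, and it dominates $\sup_k|T_{m_k}(f,g)|$.
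\end{proof}

\end{document}
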